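\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\epsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cV}{\mathcal V}
\newcommand{\sm}{\mathsf m}
\newcommand{\sx}{\mathsf x}
\newcommand{\bv}{\mathbf v}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\bf Every small periodic gravity wave\\ in deep water is unstable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.}
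The known proofs of the Benjamin--Feir and McLean instabilities are spectral and concern steady waves. We prove that instability is a property of all weakly nonlinear periodic motions of three-dimensional deep water. Every spatially periodic solution of small nonzero energy that stays bounded in a Sobolev space has a positive Lyapunov exponent, for a set of Bloch parameters of positive measure, and is nonlinearly unstable under localized perturbations. No steadiness, recurrence, symmetry or non-resonance is assumed. For a wave of size $\e$ the exponents that we find are of order $\e^2$. The proof has three ingredients: ($i$) a growth identity at a complex Bloch parameter, brought back to real parameters by subharmonicity; ($ii$) a corner of the four-wave coefficient on the first McLean curve, which rules out cancellations; ($iii$) an almost conserved wave action for the quasi-linear linearized equations.

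{\footnotesize\tableofcontents}

\section{Introduction}

The travelling waves described by Stokes \cite{St} are the simplest periodic motions of a water surface, and in deep water they are unstable. Benjamin and Feir \cite{BF} found that they amplify long modulations, see also \cite{Za}. McLean \cite{Mc} computed further, three-dimensional, instabilities along a sequence of resonance curves.

Much of this picture has been proved at small amplitude. Longitudinal perturbations are treated in \cite{BrM,NS,BMV,BCMV}, and at the nonlinear level in \cite{CSu}. Transverse instability was obtained near particular resonant points in \cite{CNS,JRSY}. The work closest to ours is that of Berti, Maspero and Radakovic \cite{BMR}. They describe the spectrum along the whole of the first two McLean curves, and find growth rates of order $\e^2$ along the first one for a Stokes wave of amplitude $\e$.

These theorems, like the recent one on Wilton ripples \cite{HMPS}, are about steady waves. A sea is not steady, and computations suggest that the phenomenon has little to do with steadiness. Instabilities are seen for standing and short-crested waves \cite{MR,IK}, and nearby weakly nonlinear wave fields are seen to separate exponentially \cite{AS}.

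The general problem can be stated as follows. Let $u(t,x)$, $x\in\R^2$, be a solution that is periodic with respect to a lattice $\Gamma$. The equations linearized at $u$ preserve the Bloch waves, that is, the products of $e^{i\theta\cdot x}$ with $\Gamma$-periodic functions. Call $\Phi_\theta(t)$ their propagator. The real part of the leading eigenvalue is now replaced by the Lyapunov exponent
\[
\lambda(\theta):=\limsup_{t\to\infty}\frac1t\log\|\Phi_\theta(t)\| .
\]

\begin{itemize}
\item {\sc Questions:} {\it Which periodic solutions have $\lambda(\theta)>0$ for some $\theta$? How large is the exponent? Is any wave stable?}
\end{itemize}

Three difficulties appear when nothing is known about the dynamics of $u$.
\begin{itemize}
\item[i)] {\sc No spectrum.} The amplitudes and phases of $u$ may change, even chaotically, on the time scale of the instability. A perturbation that grows during one time interval may decay during the next. Moreover a positive Lyapunov exponent of a truncated normal form can be destroyed by an arbitrarily small remainder, cf.\ \cite{Bo}.
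\item[ii)] {\sc Cancellations.} Many pairs of modes of $u$ may drive the same resonance, and their contributions could cancel.
\item[iii)] {\sc High frequencies.} The equations are quasi-linear, and the standard energy estimate allows a growth rate $O(\e)$, much larger than the one to be detected.
\end{itemize}

Our main result answers the questions for all regular waves of small energy.

\begin{theorem}\label{thm:intro}
For every lattice $\Gamma$ there is $s$ such that, for every $R>0$, there is $\e_0>0$ with the following property. Let $u\in C([0,\infty);H^s)$ be a $\Gamma$-periodic solution of the deep water gravity wave equations, with energy at most $\e_0^2$ and $\sup_t\|u(t)\|_{H^s}\le R$. Then either the fluid is at rest, or both of the following hold:

$\bullet$ $\lambda(\theta)>0$ on a set of Bloch parameters of positive measure;

$\bullet$ $u$ is nonlinearly unstable under localized perturbations, in the sense of Theorem \ref{thm:nonlin}.
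\end{theorem}

Quantitative statements are given in Section \ref{sec:main}. We add four comments.
\\[1mm]
{\sc 1. Generality.} The lattice is arbitrary, and the solution may have infinitely many active modes. Thus a nontrivial periodic wave of small energy either sends energy to high frequencies or is exponentially unstable. The linear stability of the quasi-periodic waves in \cite{FG} refers to perturbations with the same period, so there is no conflict.
\\[1mm]
{\sc 2. Growth rate.} If $u$ has energy $\e^2$ and size $O(\e)$ in $H^{16}$, the exponents that we find lie between two multiples of $\e^2$. This is the order found for Stokes waves in \cite{BMR}. The growth takes place among finitely many Fourier modes, so it does not depend on the choice of norm.
\\[1mm]
{\sc 3. Finite times.} The linear estimate holds on every long interval on which $u$ stays small. It therefore applies without any a priori assumption to all small smooth long-crested initial data (Corollary \ref{cor:2d}).
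\\[1mm]
{\sc 4. Limits.} We do not treat large energy or finite depth. Global regularity of $u$ is a hypothesis of Theorem \ref{thm:intro}. In the nonlinear statement the perturbation is introduced at a suitably chosen time.

\smallskip
We now describe the proof. Section \ref{sec:nf} removes the three-wave interactions.
\\[1mm]
$\bullet$ {\sc A corner on the McLean curve.} In Section \ref{sec:mclean} we select an energetic mode of $u$ and study the four-wave coupling along its first McLean curve. The contribution of that mode has a corner at $\theta=0$, and the contributions of the other modes are smooth there. This settles ii). The corner is the mean flow term of Dysthe \cite{Dy}, and reflects the singularity $|\theta|$ of the Dirichlet--Neumann operator studied in \cite{BMR}.
\\[1mm]
$\bullet$ {\sc Complex Bloch parameters.} When $\theta$ is given an imaginary part, each mode grows at a rate proportional to its group velocity. The fast modes then dominate, whatever $u$ does. In Section \ref{sec:complex} we compute the growth of the volume that they span. Each coupling between a fast and a slow mode contributes a square, with a plus sign if their Krein signatures are opposite and a minus sign otherwise. We choose $\theta$ so that the negative terms are negligible. Subharmonicity transfers the excess growth to real $\theta$, which settles i). The use of subharmonicity to bound Lyapunov exponents from below is due to Herman \cite{He}; compare the averaging formula in \cite{AB}.
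\\[1mm]
$\bullet$ {\sc Wave action.} Appendix \ref{app:action} constructs a quadratic form that varies at rate $O(\e^2)$, which settles iii). It is a modified energy in the spirit of \cite{Sh,HIT}. The same construction shows that high frequencies cannot produce exponential growth on their own. In Section \ref{sec:nonlin} this lets us adapt the bootstrap argument of \cite{FSV}.

\section{Main results}\label{sec:main}

{\bf Water waves equations.} The fluid fills $\{x_3<\eta(t,x)\}$, gravity equals $1$, and $\psi$ is the velocity potential at the surface. With $G(\eta)$ the Dirichlet--Neumann operator, $u=(\eta,\psi)$ solves \cite{Za,CS}
\begin{equation}\label{WW}
\eta_t=G(\eta)\psi,\qquad
\psi_t=-\eta-\frac{|\nabla\psi|^2}2+\frac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)} .
\end{equation}
Let $\Lambda$ be the lattice dual to $\Gamma$. We choose the unit of length so that its shortest nonzero vector has length $1$. Periodic solutions are normalized to have zero mean. Their energy is the conserved quantity
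\[
\e^2:=\text{mean value of }\tfrac12\big(\psi\,G(\eta)\psi+\eta^2\big).
\]
{\bf Linearization.} Put
\[
B:=\frac{G(\eta)\psi+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2},\qquad V:=\nabla\psi-B\nabla\eta,\qquad a:=1+B_t+V\cdot\nabla B .
\]
In terms of the good unknown $(\zeta,\phi)=(\delta\eta,\delta\psi-B\,\delta\eta)$, the linearization of \eqref{WW} is \cite{La}
\begin{equation}\label{lin}
\zeta_t=-\operatorname{div}(V\zeta)+G(\eta)\phi,\qquad \phi_t=-V\cdot\nabla\phi-a\zeta .
\end{equation}
{\bf Bloch waves.} Let $0<|\theta|\le\frac12$ and $(\zeta,\phi)=\sum_{m\in\Lambda}(\zeta_m,\phi_m)e^{i(\theta+m)\cdot x}$. A {\it mode} is a pair $j=(m,\sigma)\in\Lambda\times\{\pm\}$, and $\sigma_j:=\sigma$ is its Krein signature. We set
\[
\xi_j:=\theta+m,\qquad \omega_j:=\sigma|\xi_j|^{1/2},\qquad
w_j:=\tfrac1{\sqrt2}\big(|\xi_j|^{-1/4}\zeta_m+i\sigma|\xi_j|^{1/4}\phi_m\big).
\]
Then \eqref{lin} reads $\dot w=L_\theta(t)w$, and $\Phi_\theta(t)$ is its propagator on $\ell^2$ from time $0$ to time $t$. At $u=0$ the generator is $L_0:=\operatorname{diag}(-i\omega_j)$.

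\subsection{Linear and nonlinear instability}

Our hypothesis on a solution $u\in C(I;H^{16})$, $I$ a time interval, is
\begin{equation}\label{H}\tag{H}
\sup_{t\in I}\|u(t)\|_{H^{16}}\le M\e,\qquad M\ge2,\qquad 0<\e\le M^{-p}.
\end{equation}

\begin{theorem}[Linear instability]\label{thm:lin}
There is $p=p(\Gamma)$ with the following property. Assume \eqref{H} on $[0,T]$, with $T\ge M^p\e^{-2}$. Let $\mathsf P$ be the projector on the modes with $|m|\le M^p$. Then
\begin{equation}\label{growth}
\exp(M^{-p}\e^2T)\le\|\mathsf P\,\Phi_\theta(T)\,\mathsf P\|\le\|\Phi_\theta(T)\|\le\exp(M^p\e^2T)
\end{equation}
for all $\theta$ in a set $\Theta_T\subset\{M^{-p}\le|\theta|\le\frac12\}$ of measure at least $M^{-p}\e^2$.

If \eqref{H} holds on $[0,\infty)$, then $M^{-p}\e^2\le\lambda(\theta)\le M^p\e^2$ on a set of measure at least $M^{-p}\e^2$.
\end{theorem}

\begin{theorem}[Nonlinear instability]\label{thm:nonlin}
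Assume \eqref{H} on $[0,\infty)$. There are constants $\delta_*,C_*>0$, times $t_n\ge0$, and real $\bv_n\in H^{10}(\R^2)^2$ with $\delta_n:=\|\bv_n\|_{H^{10}}\to0$, with the following property. No solution $u+\bv$ of \eqref{WW} with
\[
\bv\in C\big([t_n,t_n+C_*|\log\delta_n|];H^{10}(\R^2)^2\big),\qquad \bv(t_n)=\bv_n,
\]
satisfies $\|\bv(t)\|_{H^{10}}\le\delta_*$ on the whole of that interval.
\end{theorem}

In other words, within a logarithmic time the perturbed solution moves a fixed distance away from $u$ or ceases to exist.

\begin{proof}[Proof of Theorem \ref{thm:intro}]
Take $s=32p$. Since $\nabla\eta$ is bounded, the Dirichlet form \eqref{dirform} is coercive and $\|u\|_{L^2}\le C_R\e$. Interpolation gives $\|u\|_{H^{16}}\le C_R\e^{1-1/(2p)}$. So, if $\e>0$ is small, \eqref{H} holds with $M=C_R\e^{-1/(2p)}$, and the two theorems apply.
\end{proof}

\begin{corollary}[Long-crested waves]\label{cor:2d}
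Let $u_0\ne0$ be smooth, of zero mean, $2\pi$-periodic in $x_1$ and independent of $x_2$. There are $c,C>0$ such that, for all small $\varepsilon>0$, the solution with datum $\varepsilon u_0$ exists on $[0,c\varepsilon^{-3}]$ and
\[
\sup_\theta\|\Phi_\theta(T)\|\ge\exp(c\,\varepsilon^2T)\qquad\text{for all }\ C\varepsilon^{-2}\le T\le c\,\varepsilon^{-3}.
\]
\end{corollary}

\begin{proof}
Berti, Feola and Pusateri \cite{BFP} prove that, for $s$ large, periodic one-dimensional data of size $\varepsilon$ in $H^{s+1}$ give solutions of size $O(\varepsilon)$ in $H^s$ for a time $c\varepsilon^{-3}$. The energy is comparable to $\varepsilon^2$, so \eqref{H} holds with $M$ independent of $\varepsilon$.
\end{proof}

\subsection{Two properties of the linearized equations}

{\bf Notation.} From now on \eqref{H} is assumed. The letter $C$ denotes constants that depend only on $\Gamma$. We write $A\lesssim A'$, or $A=O(A')$, if $|A|\le(M/|\theta|)^CA'$. Whenever $\e$ is required to be small, we mean $\e\le(|\theta|/M)^C$. We shall only use parameters with $|\theta|\ge M^{-C}$, so all these requirements are met by taking $p$ large. The space $\ell^2_s$ has the weight $\jb j^s:=\jb m^s$. Scalar products are linear in the first argument.

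For a unit vector $e\in\R^2$, the group velocities in the direction $e$ are
\[
v_j:=\sigma_j\,\frac{e\cdot\xi_j}{2|\xi_j|^{3/2}},\qquad \cV:=\operatorname{diag}(v_j).
\]

\begin{proposition}[Fiber operator]\label{prop:fiber}
$L_\theta$ is an analytic function of $u$, for $u$ small in $H^{12}$, with values in $\mathcal L(\ell^2_{s+1},\ell^2_s)$, $|s|\le6$. The difference $L_{\theta+ze}(t)-L_\theta(t)$ is bounded on $\ell^2$, is continuous in $t$, and extends holomorphically to $|z|\le|\theta|/10$, with
\begin{equation}\label{Lz}
\|L_{\theta+ze}-L_\theta+iz\cV\|\lesssim|z|(\e+|z|).
\end{equation}
\end{proposition}

Let $\cH^s:=H^{s-1/4}(\R^2)\times H^{s+1/4}(\R^2)$.

\begin{proposition}[Wave action]\label{prop:action}
System \eqref{lin} is well posed, forward and backward in time, on each fiber and on $\cH^0$.

$(i)$ On each fiber there are Hermitian forms $\cE_t$ with $\cE_t(w)=\|w\|^2+O(\e)\|w\|^2$ such that, if $\dot w=L_\theta w+f$ with $f\in C(I;\ell^2)$, then
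\[
\tfrac d{dt}\cE_t(w)=2\Re\cE_t(f,w)+O(\e^2)\|w\|^2 .
\]

$(ii)$ On $\cH^0$ there are Hermitian forms $\cE'_t$, uniformly equivalent to $\|\cdot\|^2_{\cH^0}$, such that the solutions $w=(\zeta,\phi)$ of \eqref{lin} satisfy
\[
\big|\tfrac d{dt}\cE'_t(w)\big|\le C\|w\|_{\cH^0}\|w\|_{\cH^{-1/4}} .
\]
\end{proposition}

These are proved in Appendices \ref{app:DN} and \ref{app:action}. By Dyson's series, the propagator $\Phi_{\theta+ze}(t)$ is holomorphic in $z$.

\section{Normal form}\label{sec:nf}

There are no three-wave resonances. If three nonzero vectors have sum zero and lengths $r_1\le r_2\le r_3$, then for all choices of signs
\begin{equation}\label{three}
|\pm\sqrt{r_1}\pm\sqrt{r_2}\pm\sqrt{r_3}|\ge\sqrt{r_1}+\sqrt{r_2}-\sqrt{r_1+r_2}\ge\tfrac12\sqrt{r_1}.
\end{equation}
{\bf The background.} For $\kappa=(k,\sigma)\in(\Lambda\setminus\{0\})\times\{\pm\}$ put $\omega_\kappa:=\sigma|k|^{1/2}$ and $u_\kappa:=\frac12(\eta_k+i\omega_\kappa\psi_k)$. By Appendix \ref{app:DN}, the vector field of \eqref{WW} is analytic from a neighborhood of $0$ in $H^{16}$ to $H^{29/2}$. Hence
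\[
\dot u_\kappa=-i\omega_\kappa u_\kappa+\sum_{k'+k''=k}n^\kappa_{\kappa'\kappa''}u_{\kappa'}u_{\kappa''}+\text{remainder},\qquad
|n^\kappa_{\kappa'\kappa''}|\le C|k|\,|k'|^{1/2}|k''|^{1/2},
\]
where the remainder has norm at most $C(M\e)^3$ in $\ell^2_{14}$. Let $\mathcal N$ be the bilinear map with coefficients $n^\kappa_{\kappa'\kappa''}/\big(i(\omega_{\kappa'}+\omega_{\kappa''}-\omega_\kappa)\big)$. By \eqref{three} it loses at most $3/2$ derivatives. The sequence $b:=u+\mathcal N(u,u)$ satisfies, in the norm of $\ell^2_{12}$,
\begin{equation}\label{b}
\|b\|\le CM\e,\qquad \|\dot b+i\omega b\|+\|u-b+\mathcal N(b,b)\|\le C(M\e)^3 .
\end{equation}
As $u$ is real, $\overline{b_{k,\sigma}}=b_{-k,-\sigma}$. Note also that $\sum_\kappa\jb k^{10}|b_\kappa|\le C\|b\|_{\ell^2_{12}}$.
\\[1mm]
{\bf The generator.} With $k=\xi_j-\xi_l$, the entries of $L_\theta$ are
\begin{equation}\label{entries}
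L_{jl}=\frac{-i\sigma_l}{2|\omega_j\omega_l|^{1/2}}\Big[G(\xi_j,\xi_l)+(\omega_l\xi_j+\omega_j\xi_l)\cdot V_k+\omega_j\omega_l\,a_k\Big].
\end{equation}
The matrix in brackets is Hermitian, so that
\begin{equation}\label{ham}
L_{jl}=-\sigma_j\sigma_l\overline{L_{lj}} .
\end{equation}
Expanding in $\eta$ the identity $G(\eta)e^{i\xi\cdot x+|\xi|\eta}=(|\xi|-i\xi\cdot\nabla\eta)e^{i\xi\cdot x+|\xi|\eta}$ gives, for $\xi'=\xi+k$,
\begin{equation}\label{G2}
G(\xi',\xi)=|\xi|\delta_{k,0}+(\xi'\cdot\xi-|\xi'||\xi|)\eta_k+|\xi'||\xi|\sum_{k'+k''=k}\Big(|\xi+k''|-\frac{|\xi'|+|\xi|}2\Big)\eta_{k'}\eta_{k''}+\dots
\end{equation}
To first order $V=\nabla\psi$ and $a=1-|D|\eta$. By Proposition \ref{prop:fiber} and \eqref{b},
\[
L_\theta=L_0+L_1+L_2+O(\e^3),\qquad L_1=\sum_\kappa b_\kappa L^\kappa,\qquad L_2=\sum_{\kappa,\kappa'}b_\kappa b_{\kappa'}L^{\kappa\kappa'},
\]
as operators of order one. The matrices $L^\kappa$ and $L^{\kappa\kappa'}$ shift the wave vector by $k$ and by $k+k'$. The entry $L^\kappa_{jl}$ is given by \eqref{entries} with the bracket replaced by
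\begin{equation}\label{h}
h^\kappa_{jl}:=\xi_j\cdot\xi_l-|\xi_j||\xi_l|+\frac{(\omega_l\xi_j+\omega_j\xi_l)\cdot k}{\omega_\kappa}-|k|\,\omega_j\omega_l .
\end{equation}
Define
\[
Y^\kappa_{jl}:=\frac{L^\kappa_{jl}}{i(\omega_j-\omega_l-\omega_\kappa)},\qquad Y:=\sum_\kappa b_\kappa Y^\kappa,\qquad
Q:=L_2+\tfrac12[L_1,Y]=\sum_{\kappa,\kappa'}b_\kappa b_{\kappa'}Q^{\kappa\kappa'},
\]
where $Q^{\kappa\kappa'}:=L^{\kappa\kappa'}+\frac12(L^\kappa Y^{\kappa'}-Y^\kappa L^{\kappa'})$. Both $Y$ and $Q$ inherit the symmetry \eqref{ham}. The formulas above and \eqref{three} give
\begin{equation}\label{Qbound}
|L^\kappa_{jl}|+|Y^\kappa_{jl}|\lesssim\jb k^2\jb l,\qquad |Q^{\kappa\kappa'}_{jl}|\lesssim\jb k^4\jb{k'}^4\jb l^3 .
\end{equation}
Thus $Y:\ell^2_{s+1}\to\ell^2_s$ has norm $O(\e)$ for $|s|\le6$, and $Q:\ell^2\to\ell^2_{-3}$ has norm $O(\e^2)$.

\begin{lemma}\label{lem:nf}
Let $|z|\le\e$ and $\dot w=L_{\theta+ze}w$. Then $\hat w:=(I-Y+\frac12Y^2)w$ satisfies
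\[
\|\hat w-w\|_{\ell^2_{-2}}\lesssim\e\|w\|,\qquad
\big\|\tfrac d{dt}\hat w-(L_0-iz\cV)\hat w-Qw\big\|_{\ell^2_{-3}}\lesssim\e(\e^2+|z|)\|w\| .
\]
\end{lemma}

\begin{proof}
The first bound is immediate. The map $\partial A:=\dot A+AL_0-L_0A$ is a derivation, and $\partial Y=L_1+O(\e^3)$ by \eqref{b}. Put $\mathcal C=I-Y+\frac12Y^2$. Up to operators of order three and size $O(\e^3)$,
\[
\dot{\mathcal C}+\mathcal CL_\theta-L_0\mathcal C=\partial\mathcal C+\mathcal C(L_\theta-L_0)=-L_1+\tfrac12(L_1Y+YL_1)+L_1+L_2-YL_1=Q .
\]
By \eqref{Lz}, $\mathcal C(L_{\theta+ze}-L_\theta)+iz\cV\mathcal C=O(\e|z|)$ as a map from $\ell^2$ to $\ell^2_{-2}$.
\end{proof}

\section{The first McLean curve}\label{sec:mclean}

Let $e_1=(1,0)$. The first McLean curve is $|e_1+\vartheta|^{1/2}+|e_1-\vartheta|^{1/2}=2$; it is called $\mathcal M^{(2)}$ in \cite{BMR}. We use the branch
\[
\vartheta(\tau):=\big(2\tau+2\tau^3,\ \tau\sqrt{\Delta(\tau)}\big),\qquad \Delta(\tau):=(1-4\tau^2)(2+\tau^2),\qquad |\tau|\le\tfrac12 .
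\]
A direct computation gives $|\vartheta|^2=6\tau^2+\tau^4$ and $|e_1\pm\vartheta|^{1/2}=1\pm\tau$.

\subsection{The four-wave coupling does not cancel}

The quadratic part of the energy is $2\sum_k|u_{k,+}|^2$. By \eqref{b} it follows that $\sum_{|k|\le CM}|b_{k,+}(t)|^2\ge\e^2/4$ at all times. So there is $\kappa_*=(k_*,+)$ with
\begin{equation}\label{carrier}
1\le|k_*|\le CM,\qquad \frac1T\int_0^T|b_{\kappa_*}|^4\,dt\ge M^{-C}\e^4 .
\end{equation}
Rotate the axes so that $k_*=|k_*|e_1$, and put
\[
e:=e_1,\qquad \omega_*:=|k_*|^{1/2},\qquad \theta=\theta(\tau):=|k_*|\vartheta(\tau),\qquad j_\pm:=(\pm k_*,\pm).
\]
We only consider $\tau\ne0$ so small that $|\theta|\le\frac14$. The modes $j_\pm$ have opposite signatures and are resonant:
\[
\xi_{j_+}-\xi_{j_-}=2k_*,\qquad \omega_{j_+}-\omega_{j_-}=2\omega_* .
\]

\begin{lemma}[Corner]\label{lem:corner}
Let $k+k'=2k_*$, and regard $Q^{\kappa\kappa'}_{j_+j_-}$ as a function of $\tau$.

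$(i)$ If $k\ne k_*$, it differs from an affine function by at most $M^C\jb k^{12}\tau^2$.

$(ii)$ If $\kappa=\kappa'=\kappa_*$, the same is true of $Q^{\kappa_*\kappa_*}_{j_+j_-}-\frac{8i}{\sqrt6}|k_*|^{5/2}|\tau|$.
\end{lemma}

\begin{proof}
By \eqref{entries}--\eqref{h}, the coefficient is a finite sum of products. The factors that depend on $\theta$ are polynomials, powers of $|\theta+m|$ with $m\in\{k_*,-k_*,k'-k_*\}$, and inverses of three-wave divisors built from these vectors. If $m\ne0$ then $|\theta+m|\ge\frac12$, and \eqref{three} bounds the corresponding divisors from below by an absolute constant. Hence all the terms that do not involve $m=0$ are smooth at $\tau=0$, with second derivative at most $M^C\jb k^{12}$. This proves $(i)$.

In case $(ii)$ there remain the term of \eqref{G2} containing $|\xi+k''|=|\theta|$, and the commutator, whose intermediate modes are $n=(0,\pm)$. These terms are homogeneous of degree $5/2$ in the wave vectors, so we may take $k_*=e_1$. Write $\rho=|\theta|$ and $\mu=\theta\cdot e_1$. Then $\omega_{j_\pm}=\tau\pm1$ and $\omega_n=\pm\sqrt\rho$. The terms in question add up to $i\mathcal S/(2\sqrt{1-\tau^2})$, where
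\[
\mathcal S=|\xi_{j_+}||\xi_{j_-}|\,\rho+\sum_{\omega_n=\pm\sqrt\rho}\frac{h^{\kappa_*}_{j_+n}\,h^{\kappa_*}_{nj_-}}{2\omega_n(\tau-\omega_n)} .
\]
By \eqref{h}, $h^{\kappa_*}_{j_+n}=A_++\omega_n(\mu-\tau)$ and $h^{\kappa_*}_{nj_-}=A_-+\omega_n(\mu-\tau)$, where
\[
A_\pm=\xi_{j_\pm}\cdot\theta-|\xi_{j_\pm}|\rho+\omega_{j_\pm}\mu=\pm2\mu-\rho+O(\tau^2).
\]
Here, and in the rest of this proof, the implied constants are absolute. The sum over $\omega_n$ equals
\[
\frac{A_+A_-+\rho(\mu-\tau)^2+\tau(\mu-\tau)(A_++A_-)}{\tau^2-\rho}=\frac{4\mu^2}\rho-\rho+O(\tau^2).
\]
Therefore $\mathcal S=4\mu^2/\rho+O(\tau^2)=\frac{16}{\sqrt6}|\tau|+O(\tau^2)$.
\end{proof}

For $\gamma>0$, the part of the coupling that is resonant at resolution $\gamma$ is
\begin{equation}\label{q}
q(t,\tau):=\sum_{k+k'=2k_*}\frac{\gamma}{\gamma+i(2\omega_*-\omega_\kappa-\omega_{\kappa'})}\;Q^{\kappa\kappa'}_{j_+j_-}\,b_\kappa(t)b_{\kappa'}(t).
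\end{equation}

\begin{proposition}\label{prop:q}
There are $r=M^{-C_1}$ and $c_*=M^{-C_2}$, with $C_1,C_2$ depending only on $\Gamma$, such that for every $\gamma\in(0,c_*]$ the set
\[
\Big\{\tau\in I_r:\ \frac1T\int_0^T|q(t,\tau)|^2dt\ge c_*\e^4\Big\},\qquad I_r:=\{r/2\le|\tau|\le r\},
\]
has measure at least $c_*$.
\end{proposition}

\begin{proof}
The weights in \eqref{q} do not depend on $\tau$ and have modulus at most $1$. The weight of $(\kappa_*,\kappa_*)$ is $1$. The three other pairs with $k=k'=k_*$ have weight at most $\gamma$. So Lemma \ref{lem:corner}, \eqref{b} and \eqref{Qbound} show that, on $I_r$,
\[
\Big|q(t,\tau)-\ell_t(\tau)-\tfrac{8i}{\sqrt6}|k_*|^{5/2}b_{\kappa_*}(t)^2|\tau|\Big|\le\big(M^Cr^2+(M/r)^C\gamma\big)\e^2
\]
for some affine function $\ell_t$. The mean square distance on $I_r$ from $|\tau|$ to the affine functions is $r^2/48$. By \eqref{carrier}, the root mean square of $q$ on $[0,T]\times I_r$ is therefore at least
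\[
\big(M^{-C}r-M^Cr^2-(M/r)^C\gamma\big)\e^2 .
\]
Choosing first $r$ and then the bound on $\gamma$, we make this at least $\frac12M^{-C}r\e^2$. Since $|q|\le(M/r)^C\e^2$ pointwise, the claim follows.
\end{proof}

\subsection{Resonances between modes of equal signature}

For $m,m'\in\R^2$ and $\Omega\in\R$ let
\[
f_{m,m',\Omega}(\tau):=|\vartheta(\tau)+m|^{1/2}-|\vartheta(\tau)+m'|^{1/2}-\Omega .
\]

\begin{lemma}\label{lem:nonres}
There is an absolute constant $C$ such that, if $R\ge C$, $|m|,|m'|,|\Omega|\le R$ and $|m-m'|\ge1/R$, then
\[
\big|\{\tau\in[-\tfrac12,\tfrac12]:\ |f_{m,m',\Omega}(\tau)|<R^{-C}\}\big|\le C/R .
\]
\end{lemma}

\begin{proof}
{\sc Step 1: if $m\ne m'$, then $f_{m,m',\Omega}$ does not vanish on any interval.} Suppose that it does. The function
\[
N_m:=|\vartheta+m|^2=\tau^4+6\tau^2+4m_1(\tau+\tau^3)+2m_2\tau\sqrt\Delta+|m|^2
\]
belongs to the field $\mathbb K=\C(\tau,\sqrt\Delta)$. If $\Omega=0$ then $N_m=N_{m'}$, which forces $m=m'$. So $\Omega\ne0$.

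The function $g=N_m^{1/4}$ satisfies $g^4=N_m$ and $(g-\Omega)^4=N_{m'}$. Any conjugate of $g$ over $\mathbb K$ is $\iota g$, with $\iota^4=1$, and satisfies $(\iota g-\Omega)^4=(g-\Omega)^4$. For $\iota\ne1$ this is a nontrivial polynomial equation for $g$ with constant coefficients. That is impossible, as $g$ is not constant. Hence $g=g_0+g_1\sqrt\Delta$ with $g_0,g_1\in\C(\tau)$.

Both functions $g_0\pm g_1\sqrt\Delta$ are locally bounded on $\C$ and grow at most linearly, as their fourth powers show. So $g_0$ and $g_1^2\Delta$ are polynomials, of degree at most $1$ and $2$. The quartic $\Delta$ has simple roots, so $g_1$ is a polynomial, and then $g_1=0$. Thus $N_m=g_0^4$, which gives $m_2=0$, $N_m=(\tau+m_1)^4$ and $m_1^2=1$. The same argument applies to $m'$. So $\{m,m'\}=\{e_1,-e_1\}$ and $f=\pm2\tau-\Omega$, a contradiction.

{\sc Step 2.} Let $d(R)$ be the minimum of $\max_J|f_{m,m',\Omega}|$ over the parameters allowed in the statement and over the closed intervals $J\subset[-\frac12,\frac12]$ of length $1/R$. By Step 1 and compactness, $d(R)>0$. By the Tarski--Seidenberg theorem $d$ is semi-algebraic.

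We use two standard facts \cite{BCR}. A semi-algebraic function on a half-line is bounded by a power of its argument at infinity. The number of connected components of the members of a semi-algebraic family of sets is uniformly bounded. The first fact, applied to $1/d$, gives $d(R)\ge R^{-C}$ for large $R$. By the second, $\{|f|<d(R)\}$ is a union of at most $C$ intervals. Each of them has length at most $1/R$, by the definition of $d$.
\end{proof}

\section{Complex Bloch parameters}\label{sec:complex}

Let $\tau\in I_r$ and $\theta=\theta(\tau)$. As $r$ is now fixed, $\lesssim$ hides only a power of $M$. Two large parameters $K$ and $N$ will be chosen below as powers of $M$. Until then, implied constants do not depend on them. We assume that $\e\le K^{-3}$ and $K\e^2\le c_*$.

\subsection{Fast modes}

We have $v_{j_\pm}=\frac12\omega_*^{-1}(1\pm2\tau\pm2\tau^3)(1\pm\tau)^{-3}$. For $r$ small both velocities exceed $1/(4\omega_*)$, and they differ by at least $r/(4\omega_*)$. A mode with $v_j\ge1/(4\omega_*)$ has $|\xi_j|\le4|k_*|$, so there are at most $CM^2$ such modes. By the pigeonhole principle, the set of all velocities has a gap of length $\gtrsim1$ between $v_{j_+}$ and $v_{j_-}$.

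Let $\cF$ be the set of modes above this gap. It contains exactly one of $j_\pm$, and
\begin{equation}\label{gap}
|\xi_j|\le4|k_*|\ \text{ on }\cF,\qquad v'-v''\gtrsim1,\qquad v':=\min_{j\in\cF}v_j,\quad v'':=\sup_{l\notin\cF}v_l .
\end{equation}
Let $P$ be the projector on $\cF$, let $P^\perp=I-P$, and let $\bar v:=\sum_{j\in\cF}v_j$. We study the holomorphic function
\[
\mathfrak D(z):=\det\big(P\,\Phi_{\theta+ze}(T)\,P\big),\qquad |z|\le\e,
\]
where the determinant is taken on $\C^\cF$. By \eqref{Lz} and Proposition \ref{prop:action}, the solutions of $\dot w=L_{\theta+ze}w$ satisfy
\begin{equation}\label{Ez}
\tfrac d{dt}\cE_t(w)=2\Im z\,\jb{\cV w,w}+O(\e^2)\|w\|^2 .
\end{equation}

\begin{lemma}[Upper bound]\label{lem:upper}
If $|z|\le\e$ and $\Im z\ge0$, then $\log|\mathfrak D(z)|-\bar vT\Im z\lesssim1+\e^2T$ whenever the left side is positive.
\end{lemma}

\begin{proof}
Consider the Gram determinant, for $\cE_t$, of the columns of $\Phi_{\theta+ze}(t)P$. Its logarithmic derivative at a given time is the sum of \eqref{Ez} over a basis of their span that is $\cE_t$-orthonormal at that time. Such a basis is orthonormal in $\ell^2$ up to $O(\e)$. The trace of $\cV$ on a subspace of dimension $|\cF|$ is at most $\bar v$. So the logarithmic derivative is at most $2\bar v\Im z+O(\e^2)$. Finally, $|\mathfrak D(z)|^2$ is at most the $\ell^2$ Gram determinant at time $T$.
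\end{proof}

\subsection{The growth identity}

We now take $z=iy$, where
\[
\gamma:=K\e^2,\qquad y:=\gamma/|v_{j_+}-v_{j_-}| .
\]
Put $\lambda_j:=-i\omega_j+yv_j$. For $j\in\cF$ and $l\notin\cF$, \eqref{gap} gives $\Re(\lambda_j-\lambda_l)\gtrsim K\e^2$. Define
\[
\sx_{lj}(t):=\int_0^te^{(\lambda_l-\lambda_j)(t-t')}Q_{lj}(t')\,dt' .
\]
By \eqref{Qbound}, \eqref{b} and the symmetry \eqref{ham} of $Q$,
\begin{equation}\label{sums}
\sum_{j\in\cF}\sum_l\jb l^3\big(|Q_{lj}|+|Q_{jl}|\big)\lesssim\e^2,\qquad \sum_{j\in\cF,\,l\notin\cF}|\sx_{lj}|\lesssim K^{-1}.
\end{equation}

\begin{proposition}\label{prop:identity}
If $K\ge M^C$, then
\begin{equation}\label{identity}
\log|\mathfrak D(iy)|=y\bar vT-\sum_{j\in\cF,\,l\notin\cF}\sigma_j\sigma_l\,y(v_j-v_l)\int_0^T|\sx_{lj}|^2dt+O\big(1+K^{-3/2}\e^2T\big).
\end{equation}
\end{proposition}

\begin{proof}
{\sc Step 1: an invariant cone.} Let $w$ be a solution with $0\ne w(0)\in\operatorname{Ran}P$. Put
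\[
\mathsf f:=\|P\hat w\|^2,\qquad \mathsf s:=\cE_t(w)-\mathsf f=\|P^\perp w\|^2+O(\e)\|w\|^2 .
\]
Note that $y\e\lesssim\e^2$. Lemma \ref{lem:nf} gives $\dot{\mathsf f}=2y\jb{\cV P\hat w,P\hat w}+O(\e^2)\|w\|^2$. Combining this with \eqref{Ez},
\[
\dot{\mathsf f}\ge2yv'\mathsf f+O(\e^2)\|w\|^2,\qquad \dot{\mathsf s}\le2yv''\mathsf s+O(\e^2)\|w\|^2 .
\]
As long as $\mathsf s\le\mathsf f$ we have $\|w\|^2\le3\mathsf f$. So, whenever the ratio $\mathsf s/\mathsf f$ lies in $[0,1]$,
\[
\tfrac d{dt}(\mathsf s/\mathsf f)\le-2y(v'-v'')\,\mathsf s/\mathsf f+O(\e^2).
\]
The ratio is $O(\e)$ at $t=0$. By \eqref{gap} it stays below $M^CK^{-1}$. Hence
\begin{equation}\label{cone}
\|P^\perp w\|\lesssim K^{-1/2}\|P\hat w\|\qquad\text{on }[0,T].
\end{equation}

{\sc Step 2: the Riccati equation.} Let $\mathbf w:=\Phi_{\theta+iye}(t)P$, and let $\hat{\mathbf w}$ be its transform by Lemma \ref{lem:nf}. By \eqref{cone} the matrix $U:=P\hat{\mathbf w}$ is invertible, and
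\[
\mathbf wU^{-1}=P+X+O(\e),\qquad X:=P^\perp\mathbf wU^{-1},\qquad \|X\|\lesssim K^{-1/2}.
\]
With $\mathsf L:=\operatorname{diag}(\lambda_j)$, Lemma \ref{lem:nf} gives, in $\ell^2_{-3}$,
\[
\big(\tfrac d{dt}\hat{\mathbf w}\big)U^{-1}=\mathsf L\hat{\mathbf w}U^{-1}+Q(P+X)+O(K\e^3).
\]
Applying $P$ we obtain
\begin{equation}\label{U}
\dot UU^{-1}=P\mathsf LP+PQ(P+X)+O(K\e^3).
\end{equation}
The matrix $\hat X:=P^\perp\hat{\mathbf w}U^{-1}$ equals $X+O(\e)$ in $\ell^2_{-2}$, and $X(0)=0$. The last two displays give, in $\ell^2_{-3}$,
\[
\tfrac d{dt}\hat X=\mathsf L\hat X-\hat X\mathsf L+P^\perp QP+O(K^{-1/2}\e^2).
\]
Integrating each entry, and using $\Re(\lambda_j-\lambda_l)\gtrsim K\e^2$, we find
\begin{equation}\label{Xx}
|X_{lj}-\sx_{lj}|\lesssim K^{-3/2}\jb l^3 .
\end{equation}

{\sc Step 3: the trace.} By \eqref{ham} the diagonal entries of $Q$ are imaginary. Liouville's formula, with \eqref{U}, \eqref{Xx} and \eqref{sums}, gives
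\[
\tfrac d{dt}\log|\det U|=y\bar v+\Re\sum_{j\in\cF,\,l\notin\cF}Q_{jl}\sx_{lj}+O(K^{-3/2}\e^2).
\]
Since $\dot\sx_{lj}=(\lambda_l-\lambda_j)\sx_{lj}+Q_{lj}$ and $Q_{jl}=-\sigma_j\sigma_l\overline{Q_{lj}}$,
\[
\Re(Q_{jl}\sx_{lj})=-\sigma_j\sigma_l\Big(\tfrac12\tfrac d{dt}|\sx_{lj}|^2+y(v_j-v_l)|\sx_{lj}|^2\Big).
\]
We integrate over $[0,T]$. The boundary terms are $O(1)$ by \eqref{sums}. Also $U(0)=I+O(\e)$ and $P\mathbf w(T)=(I+O(\e))U(T)$. This proves \eqref{identity}.
\end{proof}

\begin{lemma}[Lower bound]\label{lem:lower}
One can choose $K=M^C$ so that, for $\e$ small and all $\tau$ in a set $I'\subset I_r$ of measure at least $c_*/2$,
\[
\log|\mathfrak D(iy)|\ge y\bar vT+\frac{c_*}{4K}\e^2T+O(1).
\]
\end{lemma}

\begin{proof}
Let $\beta=b_\kappa b_{\kappa'}$, $\Omega=\omega_\kappa+\omega_{\kappa'}$ and $\Re\lambda<0$. Integration by parts gives
\begin{equation}\label{ibp}
\int_0^te^{\lambda(t-t')}\beta\,dt'=\frac1{\lambda+i\Omega}\Big(e^{\lambda t}\beta(0)-\beta(t)+\int_0^te^{\lambda(t-t')}(\dot\beta+i\Omega\beta)\,dt'\Big).
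\end{equation}
By \eqref{b} and \eqref{Qbound}, the sum of $|Q^{\kappa\kappa'}_{lj}|\,|\dot\beta+i\Omega\beta|$ over $\kappa,\kappa',l$ and $j\in\cF$ is $O(\e^4)$.

{\sc Choice of $\tau$.} Consider the functions $\omega_l-\omega_j-\omega_\kappa-\omega_{\kappa'}$ of $\tau$, where
\[
j=(m,\sigma),\quad l=(m+k+k',\sigma),\quad |m|\le5|k_*|,\quad |k|,|k'|\le N,\quad k+k'\ne0 .
\]
There are at most $CM^2N^4$ of them. After rescaling by $|k_*|$, each has the form treated in Lemma \ref{lem:nonres}. Applying that lemma with $R$ a large power of $MN$, we find $\delta=(MN)^{-C}$ such that all these functions have modulus at least $\delta$ outside a set of measure $c_*/2$. Let $I'$ be the set of Proposition \ref{prop:q} with this exceptional set removed.

{\sc Equal signatures.} These give the negative terms of \eqref{identity}. We split $Q_{lj}$ according to whether $|k|,|k'|\le N$ or not. In the first part we use \eqref{ibp}, whose denominator is at least $\delta$ in modulus. In the second part \eqref{b} and \eqref{Qbound} gain a factor $N^{-1}$ over \eqref{sums}. Hence
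\[
\sum_{\sigma_j=\sigma_l}|\sx_{lj}|\lesssim\frac{\e^2}\delta+\frac1{KN}.
\]
As $y(v_j-v_l)\lesssim K\e^2$, the negative terms add up to $O\big(K^{-1}N^{-2}+K\e^4\delta^{-2}\big)\e^2T$.

{\sc Opposite signatures.} These terms are nonnegative, and we keep only the pair $\{j,l\}=\{j_+,j_-\}$, for which $y(v_j-v_l)=\gamma$. If $j=j_-$, then $\lambda_l-\lambda_j=-\gamma-2i\omega_*$, and \eqref{ibp} gives
\[
\gamma\,\sx_{lj}(t)=q(t)-e^{-(\gamma+2i\omega_*)t}q(0)+O(\e^2/K).
\]
If $j=j_+$, the same formula holds for $\overline{\sx_{lj}}$, by \eqref{ham}. In both cases Proposition \ref{prop:q} yields
\[
\gamma\int_0^T|\sx_{lj}|^2dt\ge\frac{c_*}{2K}\e^2T+O\big(1+K^{-3}\e^2T\big).
\]

Inserting these bounds in \eqref{identity},
\[
\log|\mathfrak D(iy)|-y\bar vT\ge\frac{\e^2T}K\Big(\frac{c_*}2+O\big(K^{-1/2}+N^{-2}+K^2\e^4\delta^{-2}\big)\Big)+O(1).
\]
We fix $K$ and $N$ as large powers of $M$, which fixes $\delta$, and then take $\e$ small.
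\end{proof}

\subsection{Proof of Theorem \ref{thm:lin}}

Let $\tau\in I'$. The function
\[
H(z):=\frac{\log|\mathfrak D(z)|-\bar vT\Im z}{\e^2T}
\]
is subharmonic near the closed half-disc $\{|z|\le\e,\ \Im z\ge0\}$. If $p$ is large and $T\ge M^p\e^{-2}$, Lemmas \ref{lem:upper} and \ref{lem:lower} give
\[
H\le A:=M^C\ \text{ on the half-disc},\qquad H(iy)\ge c_1:=c_*/(8K).
\]
Let $\mathcal Z:=\{z\in(-\e,\e):H(z)>c_1/2\}$. Seen from $iy$, the half-circle has harmonic measure at most $2y/\e$. The set $\mathcal Z$ has harmonic measure at most $|\mathcal Z|/(\pi y)$, by comparison with the half-plane. The sub-mean value inequality gives
\[
c_1\le\frac{c_1}2+A\Big(\frac{|\mathcal Z|}{\pi y}+\frac{2y}\e\Big).
\]
Since $y/\e\le M^C\e$, we conclude that $|\mathcal Z|\ge c_1y/(4A)\ge M^{-C}\e^2$. For $z\in\mathcal Z$,
\[
\|P\Phi_{\theta(\tau)+ze}(T)P\|\ge|\mathfrak D(z)|^{1/|\cF|}\ge\exp(M^{-C}\e^2T).
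\]

Let $\Theta_T$ be the set of $\theta$ in the annulus of the statement for which the first inequality in \eqref{growth} holds. It is closed, as $\Phi_\theta(T)$ is continuous in $\theta$. For $p$ large it contains the points $\theta(\tau)+ze$ with $\tau\in I'$ and $z\in\mathcal Z$. The map $(\tau,z)\mapsto\theta(\tau)+ze$ is injective on $I_r\times\R$, with Jacobian at least $1$ in modulus. By Fubini's theorem, $|\Theta_T|\ge M^{-C}\e^2$.

On these fibers Proposition \ref{prop:action}$(i)$ gives $\|\Phi_\theta(t)\|\le2\exp(M^C\e^2t)$. This proves the last inequality in \eqref{growth} and the upper bound on $\lambda(\theta)$.

Finally, suppose that \eqref{H} holds on $[0,\infty)$. The sets $\Theta_n$, $n\in\mathbb N$ large, lie in a fixed disc. So the set of $\theta$ that belong to infinitely many of them has measure at least $M^{-p}\e^2$. On this set $\lambda(\theta)\ge M^{-p}\e^2$. \qed

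\section{Nonlinear instability}\label{sec:nonlin}

In this section constants may depend on $u$. Let $\Phi(t,t')$ be the propagator of \eqref{lin} on $\cH^0$, write $\|\cdot\|_s$ for the norm of $\cH^s$, and define the uniform exponents
\[
\Lambda_s:=\limsup_{T\to\infty}\frac1T\log\sup_{t\ge0}\|\Phi(t+T,t)\|_{\cH^s\to\cH^0}.
\]
By Proposition \ref{prop:action}$(ii)$, $\Lambda_0$ is finite. The propagator is the direct integral of its Bloch fibers, and the sets $\Theta_T$ have positive measure and stay away from $\theta=0$. So Theorem \ref{thm:lin} gives $\Lambda_0>0$. We first show that smooth data attain this rate.

\begin{lemma}\label{lem:smooth}
$\Lambda_{11}=\Lambda_0$.
\end{lemma}

\begin{proof}
The flow preserves the symplectic form $\int(\zeta\phi'-\phi\zeta')\,dx$, which identifies the dual of $\cH^s$ with $\cH^{-s}$. Hence, for $s\ge0$,
\begin{equation}\label{dual}
\|\Phi(t+T,t)\|_{\cH^s\to\cH^0}=\|\Phi(t,t+T)\|_{\cH^0\to\cH^{-s}} .
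\end{equation}
For every $\nu>0$, Proposition \ref{prop:action}$(ii)$ and interpolation give $|\frac d{dt}\cE_t'(w)|\le2\nu\cE'_t(w)+C_\nu\|w\|_{-11}^2$. Integrating backward from time $t+T$,
\[
\|\Phi(t,t+T)w\|_0^2\le Ce^{2\nu T}\|w\|_0^2+C_\nu\int_0^Te^{2\nu(T-T')}\|\Phi(t+T-T',t+T)w\|_{-11}^2\,dT' .
\]
By \eqref{dual}, $\Lambda_0\le\max(\nu,\Lambda_{11})$. Now take $\nu<\Lambda_0$. The inequality $\Lambda_{11}\le\Lambda_0$ is obvious.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonlin}]
Let $u+\bv$ be a solution with $\|\bv\|_{H^{10}}\le\delta_*$, where $\delta_*$ is small. Let $w=(\bv_1,\bv_2-B\bv_1)$ be its good unknown. By Appendix \ref{app:DN}, $w$ solves \eqref{lin} with a source term $\mathcal R$ such that
\begin{equation}\label{R}
\|\mathcal R\|_0\le C\|\bv\|_{H^4}^2\le C\|\bv\|_{H^{-1/4}}^{48/41}\|\bv\|_{H^{10}}^{34/41}\le C\|w\|_0^{7/6}.
\end{equation}

Choose $\Lambda_-<\Lambda'<\Lambda_0<\Lambda_+<\frac76\Lambda_-$. Then $\|\Phi(t,t')\|\le Ce^{\Lambda_+(t-t')}$ for $t\ge t'\ge0$. By Lemma \ref{lem:smooth} there are arbitrarily large $T$, times $t_0\ge0$, and real data $w_0$ with $\|w_0\|_{11}=1$, such that
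\[
w_{\rm lin}(t):=\Phi(t,t_0)w_0\qquad\text{satisfies}\qquad \|w_{\rm lin}(t_0+T)\|_0\ge e^{\Lambda'T}.
\]
Let $t_1\in[t_0,t_0+T]$ maximize $e^{-\Lambda_-t}\|w_{\rm lin}(t)\|_0$. For a small $\alpha>0$ put $\delta:=\alpha/\|w_{\rm lin}(t_1)\|_0$. Then
\[
\delta\le\alpha e^{-(\Lambda'-\Lambda_-)T},\qquad \|\delta w_{\rm lin}(t)\|_0\le\alpha e^{-\Lambda_-(t_1-t)}\quad\text{on }[t_0,t_1].
\]

Suppose that the solution with $w(t_0)=\delta w_0$ exists and satisfies $\|\bv\|_{H^{10}}\le\delta_*$ on $[t_0,t_1]$. As long as $\|w(t)\|_0\le2\alpha e^{-\Lambda_-(t_1-t)}$, Duhamel's formula and \eqref{R} give
\[
\|w(t)-\delta w_{\rm lin}(t)\|_0\le C\alpha^{7/6}\int_{t_0}^te^{\Lambda_+(t-t')}e^{-\frac76\Lambda_-(t_1-t')}dt'\le C\alpha^{7/6}e^{-\Lambda_-(t_1-t)} .
\]
The constant does not depend on $T$, $t_0$, $\alpha$ or $\delta_*$. Fix $\alpha$ with $C\alpha^{1/6}\le\frac12$. By continuity the bound holds up to $t_1$, and so $\|w(t_1)\|_0\ge\alpha/2$. This contradicts $\|\bv(t_1)\|_{H^{10}}\le\delta_*$ if $\delta_*$ is a small multiple of $\alpha$.

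Finally $\|\bv(t_0)\|_{H^{10}}\le C\delta$ and $t_1-t_0\le T\le C|\log\delta|$. The theorem follows on letting $T\to\infty$.
\end{proof}

\appendix

\section{The fiber Dirichlet--Neumann operator}\label{app:DN}

{\bf A formula for $G$.} The change of variables $x_3\mapsto x_3+\eta(x)$ turns the Dirichlet form of the fluid domain into
\begin{equation}\label{dirform}
\int_{x_3<0}(I+\sm)\nabla\Psi\cdot\overline{\nabla\Psi'},\qquad
\sm=\begin{pmatrix}0&-\nabla\eta\\-\nabla\eta^\top&|\nabla\eta|^2\end{pmatrix}.
\end{equation}
For any small symmetric matrix $\sm(x)$, let $G[\sm]$ be the Dirichlet--Neumann operator of this form. Put $\mathsf H:=L^2(\R_-;\C^3)$ and $d(\xi)f:=(i\xi f,\partial_3f)$. We use the Fourier multipliers in $x$
\[
E(\xi):=d(\xi)e^{|\xi|x_3}\in\mathsf H,\qquad \Pi(\xi):=d(\xi)\,(\xi\cdot\xi-\partial_3^2)^{-1}d(\bar\xi)^*\in\mathcal L(\mathsf H),
\]
with the Dirichlet condition at $x_3=0$. For real $\xi$ we have $E^*E=|\xi|$, and $\Pi$ is the orthogonal projector on the gradients of functions with zero trace. In particular $\Pi E=0$.

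The solution with trace $\phi$ is characterized by $\nabla\Psi-E\phi\in\operatorname{Ran}\Pi$ and $\Pi(I+\sm)\nabla\Psi=0$. Hence $\nabla\Psi=(I+\Pi\sm)^{-1}E\phi$, and
\begin{equation}\label{Gformula}
G[\sm]=|D|+E^*\sm(I+\Pi\sm)^{-1}E .
\end{equation}
This holds for periodic functions, on each Bloch fiber, and on $\R^2$.

If $n\ge2$, multiplication by a function in $H^n(\R^2/\Gamma)$ is bounded on $H^s$ for $|s|\le n$, in all three settings. The Neumann series in \eqref{Gformula} therefore shows that
\begin{equation}\label{Ganalytic}
H^n\ni\sm\mapsto G[\sm]\in\mathcal L(H^{s+1/2},H^{s-1/2})\quad\text{is analytic near }0,\qquad |s|\le n .
\end{equation}
So the vector field of \eqref{WW}, and also $V$ and $B$, are analytic functions of small $u\in H^s$, $s\ge5$, with values in $H^{s-3/2}$. Each time derivative costs at most $3/2$ further derivatives. In particular $a\in H^{s-3}$.

\begin{proof}[Proof of Proposition \ref{prop:fiber}]
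The first claim follows from the above. For the second, fix a real $\xi_0\ne0$. On the complex ball $|\xi-\xi_0|\le|\xi_0|/5$ we have $\Re(\xi\cdot\xi)\ge|\xi_0|^2/2$. On this ball the powers of $|\xi|=(\xi\cdot\xi)^{1/2}$ are holomorphic, and so are $E(\xi)$, $E(\bar\xi)^*$ and $\Pi(\xi)$. Moreover $\|E\|\le C|\xi_0|^{1/2}$ and, by the Lax--Milgram lemma, $\|\Pi\|\le C$. By Cauchy's estimate, the increment of each of these multipliers from $\xi_0$ to $\xi_0+ze$ gains a factor $C|z|/|\xi_0|$.

By \eqref{lin} and \eqref{Gformula}, each block of $L_\theta-L_0$ is a sum of products of total order at most one. Their factors are such multipliers, multiplication operators, and $(I+\Pi\sm)^{-1}$. Each product contains a factor of size $O(\e)$. So the increment of $L_\theta-L_0$ has order zero and norm $O(\e|z|)$. The increment of $L_0$ is $-iz\cV+O(|z|^2)$.
\end{proof}

\noindent{\bf Localized perturbations.} Let $u$ be periodic, with matrix $\sm$ and potential $\Psi$. Let $\bv\in H^4(\R^2)^2$ be small, and let $\sm'$ be the matrix of $\eta+\bv_1$. The gradient of the potential of $u+\bv$ is $\nabla\Psi+\mathsf F$, where
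\[
\mathsf F=(I+\Pi\sm')^{-1}\big[E\bv_2-\Pi(\sm'-\sm)\nabla\Psi\big]\in H^3(\R^2;\mathsf H).
\]
Consequently
\[
G(\eta+\bv_1)(\psi+\bv_2)-G(\eta)\psi=E^*\big[(I+\sm')\mathsf F+(\sm'-\sm)\nabla\Psi\big].
\]
The increment of the vector field of \eqref{WW} is thus an analytic function of $\bv\in H^4(\R^2)^2$ with values in $H^2(\R^2)^2$, uniformly in time. This gives the first inequality in \eqref{R}.

\section{Wave action}\label{app:action}

We prove Proposition \ref{prop:action}. We set $\mathsf c=0$ on a Bloch fiber and $\mathsf c=1$ on $\R^2$; in the second case the implied constants do not involve $\theta$. Let $A_0:=|D|+\mathsf c$, and give $H^s$ the norm $\|A_0^s\cdot\|$.
\\[1mm]
{\bf Step 1: Lagrangian variables.} Fix $t_0$, and let $\varphi$ be the flow of $V$ starting at time $t_0$, for $|t-t_0|\le1$. Put $J=\det\nabla\varphi$ and $\mathfrak a=(a\circ\varphi)/J$. A change of variables in \eqref{dirform} gives $J\,(G(\eta)\phi)\circ\varphi=G[\sm_t](\phi\circ\varphi)$, where
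\[
I+\sm_t=J\,\mathsf D^{-1}(I+\sm\circ\varphi)\mathsf D^{-\top},\qquad \mathsf D=\operatorname{diag}(\nabla\varphi,1).
\]
For $f=J^{1/2}(a^{1/2}\zeta)\circ\varphi$ and $g=J^{1/2}(a^{-1/2}\phi)\circ\varphi$, system \eqref{lin} becomes
\[
\dot f=(\cA-\mathsf c)g+\beta f,\qquad \dot g=-f-\beta g,\qquad
\cA:=\mathfrak a^{1/2}G[\sm_t]\mathfrak a^{1/2}+\mathsf c,\qquad \beta:=\frac{\dot{\mathfrak a}}{2\mathfrak a}.
\]
Changing $t_0$ conjugates this system by a constant unitary operator. So the forms constructed below do not depend on $t_0$, and we may estimate them at $t=t_0$.

The functions $\sm_t$ and $\mathfrak a-1$ are $C^2$ in time with values in $H^2$. They and their first two derivatives are $O(\e)$. At $t=t_0$ all of these are analytic, translation equivariant functions of $u(t_0)\in H^8$.
\\[1mm]
{\bf Step 2: fractional powers.} By \eqref{Ganalytic}, $\cA=A_0^{1/2}(I+\mathsf B)A_0^{1/2}$, with $\mathsf B=O(\e)$ on $H^s$ for $|s|\le1$. The usual resolvent formula for powers gives, for $0<|\nu|<1$,
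\[
\cA^\nu-A_0^\nu=\frac{\sin\pi\nu}\pi\int_0^\infty\lambda^\nu R_\lambda\mathsf B(I+C_\lambda\mathsf B)^{-1}R_\lambda\,d\lambda,\qquad
R_\lambda:=\frac{A_0^{1/2}}{A_0+\lambda},\quad C_\lambda:=\frac{A_0}{A_0+\lambda}.
\]
Here $\|C_\lambda\|\le1$ and $\int_0^\infty\lambda^\nu\|R_\lambda f\|_{H^s}^2d\lambda=c_\nu\|f\|_{H^{s+\nu/2}}^2$. By the Cauchy--Schwarz inequality, $\cA^\nu$ is an analytic function of $\mathsf B$ with values in $\mathcal L(H^{s+\nu/2},H^{s-\nu/2})$, $|s|\le1$. In particular it is $C^2$ in time.

Put $F:=\cA^{1/4}$, $\Omega:=\cA^{1/2}$ and $W_\pm:=(F^{-1}f\pm iFg)/\sqrt2$. Then
\begin{equation}\label{W}
\dot W_\pm=\mp i\Omega W_\pm+\mathsf NW_\pm+SW_\mp+\tfrac{i\mathsf c}2\,\Omega^{-1}(W_+-W_-),
\end{equation}
where
\[
\mathcal M:=(\dot F-F\beta)F^{-1},\qquad \mathsf N:=\tfrac12(\mathcal M-\mathcal M^*),\qquad S:=-\tfrac12(\mathcal M+\mathcal M^*).
\]
The operators $\mathsf N$, $S$ and $\dot S$ are $O(\e)$ on $L^2$.

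The operators $\Omega(t)$ are self-adjoint with common domain $H^{1/2}$, and $C^1$ in time as maps $H^{1/2}\to L^2$. By Kato's theorem \cite{Ka}, such a family generates a unitary propagator that preserves the domain. The other terms of \eqref{W} are bounded, so well-posedness follows. The identities below are computed for this propagator and data in the domain. They extend to all solutions, and to source terms, by density and Duhamel's formula.
\\[1mm]
{\bf Step 3: the first corrector.} The self-adjoint operator
\[
Z:=\frac1\pi\int_0^\infty\lambda^{1/2}(\cA+\lambda)^{-1}S(\cA+\lambda)^{-1}d\lambda
\]
solves $\Omega Z+Z\Omega=S$. The resolvent has norm $O((1+\lambda)^{-3/4})$ from $H^{-1/4}$ to $L^2$, and $(\cA+\lambda)^{-1}\dot\cA=O(\e)$ on $L^2$. Hence $Z$ and $\dot Z$ are $O(\e)$ from $H^{-1/4}$ to $L^2$. Define
\[
\cE'_t:=\|W\|^2+4\Im\jb{ZW_+,W_-}.
\]
When we differentiate, the term $4\Re\jb{SW_+,W_-}$ coming from $\|W\|^2$ cancels with $4\Im\jb{-i(Z\Omega+\Omega Z)W_+,W_-}$. What remains is
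\begin{equation}\label{Eprime}
\tfrac d{dt}\cE'_t=4\Im\jb{\dot ZW_+,W_-}+O(\e^2+\mathsf c)\|W\|\,\|W\|_{H^{-1/4}} .
\end{equation}
For $\mathsf c=1$ this proves $(ii)$.
\\[1mm]
{\bf Step 4: the second corrector.} Let $\mathsf c=0$, and let $w_\pm$ be the two halves of $w$. At $t=t_0$ we have $W=w+O(\e)\|w\|$. By Steps 1 and 2,
\[
\dot S=\sum_\kappa u_\kappa S^\kappa+O(\e^2),
\]
where $S^\kappa$ shifts wave vectors by $k$ and has entries $O(\jb k^8)$. The formula for $Z$ then gives $\dot Z=\sum_\kappa u_\kappa Z^\kappa+O(\e^2)$, with
\[
Z^\kappa(\xi',\xi)=\frac{S^\kappa(\xi',\xi)}{|\xi|^{1/2}+|\xi'|^{1/2}} .
\]
Define
\[
\tilde Z^\kappa(\xi',\xi):=\frac{Z^\kappa(\xi',\xi)}{i(\omega_\kappa+|\xi|^{1/2}+|\xi'|^{1/2})},\qquad \tilde Z:=\sum_\kappa u_\kappa\tilde Z^\kappa .
\]
By \eqref{three} the divisor is $\gtrsim1$, and it is at least $\frac12\max(|\xi|,|\xi'|)^{1/2}$ when this maximum exceeds $4|k|$. So the entries of $\tilde Z^\kappa$ are $O\big(\jb k^9/(1+|\xi|+|\xi'|)\big)$. Hence $\tilde Z$ is $O(\e)$ both from $\ell^2_{-1}$ to $\ell^2$ and from $\ell^2$ to $\ell^2_1$.

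Now $\dot u_\kappa+i\omega_\kappa u_\kappa=O(\e^2)$ in $\ell^2_{12}$, and $L_\theta-L_0=O(\e)$ from $\ell^2$ to $\ell^2_{-1}$. Therefore
\[
\tfrac d{dt}\jb{\tilde Zw_+,w_-}=-\sum_\kappa u_\kappa\jb{Z^\kappa w_+,w_-}+O(\e^2)\|w\|^2 .
\]
By \eqref{Eprime}, the form $\cE_t:=\cE'_t+4\Im\jb{\tilde Zw_+,w_-}$ satisfies $(i)$. \qed

\end{document}
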